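# Gumbel fluctuations and a doubled Poisson edge for random symmetric Toeplitz matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sen and Virág proved a law of large numbers for the top eigenvalue of a random symmetric Toeplitz matrix and conjectured Gumbel fluctuations. We prove this conjecture, with an explicit centering and under a moment condition weaker than theirs. The two spectral edges converge to independent Poisson processes in which every point is doubled. Under the original moment condition we also prove convergence of moments and determine the top eigenvectors.

## 1. Introduction

Let $T_n=(a_{|i-j|})_{0\le i,j<n}$, where $a_0,\dots,a_{n-1}$ are independent real random variables with mean 0 and variance 1. Their laws may depend on $n$. Eigenvalues are ordered as $\lambda_1\ge\lambda_2\ge\cdots$. Let $\mathsf{Sin}$ be convolution with $\operatorname{sinc}t=\sin(\pi t)/(\pi t)$, and put
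$$\kappa=\|\mathsf{Sin}\|_{2\to4}^4=0.68698\ldots$$
The numerical value is due to Garsia, Rodemich and Rumsey [8].

### Previous results

Bryc, Dembo and Jiang [4] raised the problem of the norm of $T_n$. Meckes [10] found its order $\sqrt{n\log n}$, and Adamczak [1] proved concentration. Sen and Virág [13] proved that if
$$\sup_{n,k}\mathbb E|a_k|^\gamma<\infty\quad\text{for some }\gamma>2,\tag{SV}$$
then $\lambda_1(T_n)/\sqrt{2n\log n}\to\sqrt\kappa$ in $L^\gamma$. They asked for the next term (their Question 3). They also conjectured an eigenvector profile, a Poisson edge and a Gumbel limit (Conjectures 1, 4 and 5).

Onatski [11] extended the first-order limit to rectangular and nonsymmetric matrices. He also proved a one-sided second-order bound for Gaussian rectangular circulants. Gumbel limits are known for the maximum of the periodogram [7, 9], which is the explicitly diagonalizable circulant case, and for random Laplacian matrices [5]. For $T_n$, to my knowledge, the first-order limit is the best previous result, even for Gaussian entries.

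### New results

The range of $\mathsf{Sin}$ is the Paley–Wiener space
$$\mathcal P=\Big\{G(t)=\int_I g(x)e^{2\pi itx}\,dx:\ g\in L^2(I)\Big\},\qquad I=[-\tfrac12,\tfrac12].$$
By Lemma 3 below, there is a unique positive even $f\in L^2(I)$ of norm 1 whose transform $F\in\mathcal P$ satisfies $\|F\|_4^4=\kappa$. The operator $AG=\kappa^{-1}\mathsf{Sin}(F^2G)$ on $\mathcal P$ has eigenvalues
$$\alpha_0=1,\qquad \alpha_1=\tfrac13,\qquad \alpha_2\ge\alpha_3\ge\dots\ge0,\qquad \sum_{i\ge2}\alpha_i\le\tfrac16 .$$
Define
$$\sigma^2=\int_Ix^2f(x)^2\,dx,\qquad \Delta=\prod_{i\ge2}\Big(\frac{1-\alpha_i}{1-3\alpha_i}\Big)^{1/2},\qquad c_*=\frac{\sigma\Delta}{\sqrt3},$$
and normalize the eigenvalues by
$$u=\sqrt{2\log(c_*n)},\qquad M=\frac{T_n}{\sqrt{\kappa n}},\qquad \xi^\pm_{n,k}=u\big(\lambda_k(\pm M)-u\big).$$

Our moment condition is
$$\frac{\log n}{n}\sum_{k=1}^{n-1}\mathbb E\Big[a_k^2\min\Big(1,\ |a_k|\sqrt{\tfrac{\log n}{n}}\Big)\Big]\longrightarrow0.\tag{L}$$
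It follows from (SV). For i.i.d. entries with a fixed law, splitting at $|a|=n^{1/4}$ shows that it follows from $\mathbb E[a^2\mathbf 1_{|a|>x}]=o(1/\log x)$. This is the condition used by Lin and Liu [9] for the periodogram.

**Theorem 1.** *Assume (L). Let $\zeta_1^\pm>\zeta_2^\pm>\cdots$ be the points of two independent Poisson processes with intensity $e^{-x}dx$. Then, in finite-dimensional distributions and jointly for the two signs,*
$$(\xi^\pm_{n,1},\xi^\pm_{n,2},\xi^\pm_{n,3},\xi^\pm_{n,4},\dots)\Rightarrow(\zeta_1^\pm,\zeta_1^\pm,\zeta_2^\pm,\zeta_2^\pm,\dots).$$
*In particular,*
$$\lambda_1(T_n)=\sqrt{2\kappa n\log n}+\sqrt{\frac{\kappa n}{2\log n}}\,\big(\log c_*+\mathcal G_n\big),\qquad \mathbb P(\mathcal G_n\le x)\to e^{-e^{-x}}.$$
*The same expansion holds for $\|T_n\|$ with $2c_*$ in place of $c_*$.*

This proves Conjecture 5 and answers Question 3 of [13]. It also settles Conjecture 4: the edge is Poisson if each pair of eigenvalues is counted once, but not if they are counted separately. Section 5.4 shows that $o(1/\log x)$ cannot be replaced by $O(1/\log x)$.

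For $0\le m<n$, put $s_m=(m-\frac{n-1}2)/n$ and $p_t(m)=n^{-1/2}f(s_m)e^{2\pi its_m}$. For $0<t<n/2$, let $K_t$ be the orthogonal projection onto $\operatorname{span}\{p_t,p_{-t}\}$.

**Theorem 2.** *Assume (SV).*

*(a) The variables $|\mathcal G_n|^\gamma$ are uniformly integrable. Hence the $L^\gamma$ error in the Sen–Virág theorem has exact order $1/\log n$. With $\gamma_E$ denoting Euler's constant,*
$$\mathbb E\lambda_1(T_n)=\sqrt{2\kappa n\log n}+\sqrt{\frac{\kappa n}{2\log n}}\big(\log c_*+\gamma_E+o(1)\big),\qquad \operatorname{Var}\lambda_1(T_n)\sim\frac{\pi^2\kappa n}{12\log n}.$$

*(b) Let $\mathsf E_n$ be the spectral projection for the two largest eigenvalues of $T_n$. Then $\inf_t\|\mathsf E_n-K_t\|\to0$ in probability.*

So the top eigenvector is asymptotically a sinusoid with envelope $f$. This is the envelope predicted in Conjecture 1 of [13]. Our statement differs from that conjecture in having two mirror frequencies $\pm t$ and a real parameter $t$.

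### Method

We start from the circulant embedding of [13] and its idea of separating large Fourier coefficients into blocks. Section 2 proves that the variational problem is nondegenerate. Section 3 finds the exact tail of the top eigenvalue of one block, in the spirit of the Rice and Laplace methods for Gaussian fields [12]. Section 4 decouples the blocks with error $o(1/u)$, where the decoupling error in [13] is $O(1)$. Section 5 treats general entries by Lindeberg replacement in a soft maximum, following Chatterjee [6]. See [2, 14] for related matrix comparison theorems.

Throughout, $C$ and $c$ denote positive constants that may change from line to line, and $n$ is large.

## 2. The variational problem

Write $G_t=G(\cdot-t)$ and $k_t=\operatorname{sinc}(\cdot-t)$. For $G\in\mathcal P$ we have $G(t)=\langle k_t,G\rangle$ and $\|k_t\|_2=1$, so $\|G\|_\infty\le\|G\|_2$. Also,
$$\kappa=\sup\{\|G\|_4^4:G\in\mathcal P,\ \|G\|_2=1\}\ge\int\operatorname{sinc}^4=\tfrac23 .$$
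For integrable $w\ge0$, the operator $B_w=\int w(t)\,k_t\otimes k_t\,dt$ on $\mathcal P$ is positive. Its quadratic form is $\int w|G|^2$ and its trace is $\int w$.

Existence, and uniqueness among symmetric decreasing $f$, are in [8]. We need more, and give a self-contained proof.

**Lemma 3.**

1. *There is a unique continuous, positive, even $f$ on $I$ whose transform $F$ is a maximizer. The maximizers are exactly the functions $e^{i\vartheta}F_t$.*
2. *If $\|G_m\|_2=1$ and $\|G_m\|_4^4\to\kappa$, then the $L^2$ distance from $G_m$ to the set of maximizers tends to 0.*
3. *$AF=F$ and $AF'=F'/3$. The other eigenvalues of $A$ sum to at most $1/6$.*
4. *$|F(t)|\le C/(1+|t|)$.*

*Proof. Existence and (2).* Since $\|G_m\|_\infty^2\ge\|G_m\|_4^4$, we may translate so that $|G_m(0)|\ge1/2$. Any subsequence has a further subsequence converging weakly, hence pointwise, to some $G\neq0$. Put $s=\|G\|_2^2$. The Brezis–Lieb lemma [3] gives $\|G_m\|_4^4=\|G\|_4^4+\|G_m-G\|_4^4+o(1)$. Thus $\kappa\le\kappa s^2+\kappa(1-s)^2$. So $s=1$ and the convergence is strong.

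*Reduction to positive even functions.* A maximizer $G$ satisfies the Euler–Lagrange equation $B_{|G|^2}G=\kappa G$. This operator has trace 1 and $\kappa>1/2$, so the eigenvalue is simple. Since $\bar G$ is also an eigenvector, we may take $G$ real after changing its phase.

Then $\kappa g=g*g*g$ on $I$, so $g$ is continuous on $I$, and $h=|g|$ is even. Because $\|G\|_4^4=\|g*g\|_2^2\le\|h*h\|_2^2$, the transform of $h$ is also a maximizer. Hence $\kappa h=h*h*h$ on $I$. The continuous function $h*h$ equals 1 at 0, so this equation spreads positivity of $h$ by a fixed distance. Therefore $h>0$ on $I$.

Write $g=he^{i\varphi}$ with $\varphi$ continuous. The equality $|g*g|=h*h$ forces $\varphi(x)+\varphi(x')=2\varphi(\frac{x+x'}2)$. So $\varphi$ is affine, and $G$ is a translate of the transform of $h$, up to a phase.

*Uniqueness.* Suppose $F\ne G$ are maximizers with $f,g$ positive and even. Put $b=\langle F,G\rangle\in(0,1)$ and $w=F^2+FG+G^2$. We have $F(0)^2=\|F\|_\infty^2\ge\kappa$, and likewise for $G$. Also $\|F\otimes F+G\otimes G\|=1+b$. Hence
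$$\tfrac43\le F(0)^2+G(0)^2\le1+b,\qquad w(0)\le\tfrac32(1+b).\tag{1}$$
The Fourier transform of $w$ is supported in $[-1,1]$, so the trace of $B_w$ on even functions is
$$\tfrac12\int w(t)(1+\operatorname{sinc}2t)\,dt=\frac{2+b}2+\frac{w(0)}4\le\frac12+\frac78(1+b).$$
The Euler–Lagrange equations give $\int F^3G=\int FG^3=\kappa b$. Cauchy–Schwarz then gives $\int F^2G^2\ge\kappa b^2$. Expanding,
$$\int w(F-G)^2=\kappa\|F-G\|_2^2,\qquad \int w(F+G)^2\ge\kappa(1+2b)\|F+G\|_2^2 .$$
The functions $F\pm G$ are even and orthogonal, so the same trace is at least $2\kappa(1+b)\ge\frac43(1+b)$. This gives $1+b\le12/11$, contradicting (1).

*Proof of (3).* Differentiating $\mathsf{Sin}(F^3)=\kappa F$ gives $AF'=F'/3$. Since $A=\kappa^{-1}B_{F^2}$, the remaining eigenvalues sum to $1/\kappa-4/3\le1/6$.

*Proof of (4).* Let $\mu(r)=\sup_{|t|\ge r}|F(t)|$, which tends to 0. Splitting $\kappa F(t)=\int\operatorname{sinc}(t-s)F(s)^3ds$ at $|s|=r$ gives $\kappa\mu(2r)\le(\pi r)^{-1}+\mu(r)^2$. For large $r$ this yields $2r\mu(2r)\le1+\frac12r\mu(r)$. So $r\mu(r)$ is bounded. ∎

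## 3. One block

### 3.1 The local operator

Let $\mathcal H$ be the real Hilbert space of real-valued functions in $\mathcal P$. If real $G_1,G_2\in L^2$ have Fourier transforms supported in $[-1,1]$, Parseval's identity gives
$$\tfrac12\sum_{j\in\mathbb Z}G_1(j/2)G_2(j/2)=\int G_1G_2.\tag{2}$$
This applies to elements of $\mathcal H$ and to products of two elements of $\mathcal H$. In particular, $(VG)_j=2^{-1/2}G(j/2)$ defines an isometry $V:\mathcal H\to\ell^2(\mathbb Z)$. The projection $\Pi=VV^*$ has entries $\frac12\operatorname{sinc}\frac{j-l}2$.

Put $\rho=\sqrt{2/\kappa}$. For a bounded real sequence $d$, define
$$\mathsf H(d)=\rho V^*\operatorname{diag}(d)V,\qquad\text{so that}\quad\|\mathsf H(d)\|\le\rho\|d\|_\infty .$$
With $\Phi(G)_j=(2\kappa)^{-1/2}G(j/2)^2$, we have
$$\langle G,\mathsf H(d)G\rangle=\langle d,\Phi(G)\rangle,\qquad\|\Phi(G)\|_1=\rho\|G\|_2^2,\qquad\|\Phi(G)\|_2^2=\|G\|_4^4/\kappa.\tag{3}$$

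Let $\phi_t=\Phi(F_t)$. By (2), $\mathsf H(\phi_t)=A_t$, the translate of $A$ by $t$. Put $\omega=2\|F'\|_2/\sqrt3=4\pi\sigma/\sqrt3$, so that $c_*=\omega\Delta/(4\pi)$. Dots denote derivatives in $t$. From (2) and Lemma 3,
$$\|\phi_t\|_2=1,\quad\|\dot\phi_t\|_2=\omega,\quad\langle\phi_t,\ddot\phi_t\rangle=-\omega^2,\quad\|\ddot\phi_t\|_1\le C,\quad\|\phi_s-\phi_t\|_2\ge c\min(1,|s-t|).\tag{4}$$
The last bound follows from $\|\phi_s-\phi_t\|_2^2=\kappa^{-1}\int(f*f)(x)^2\,|1-e^{2\pi i(s-t)x}|^2dx$.

Choose an orthonormal eigenbasis $\psi_i$ of $A$ in $\mathcal H$, with $\psi_0=F$ and $\psi_1=F'/\|F'\|_2$. Define
$$X_i(t)=\langle\psi_i(\cdot-t),\mathsf H(d)F_t\rangle,\qquad Y(t)=-\sqrt3X_1(t),\qquad Z(t)=\sum_{i\ge2}\frac{X_i(t)^2}{1-\alpha_i}.$$
Then $X_0(t)=\langle d,\phi_t\rangle$ and $\dot X_0=\omega Y$.

Call $d$ *$(y,\eta)$-tame* if $d=d'+d''$ with $\|d'\|_2\le(1+\eta)y$ and $\|d''\|_\infty\le\eta y$.

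**Lemma 4.** *For every sufficiently small $\delta>0$ there is $\eta\in(0,\delta^2]$ with the following property. Let $d$ be finitely supported and $(y,\eta)$-tame. Put $\lambda=\lambda_1(\mathsf H(d))$ and $U=\{t:X_0(t)>(1-\delta^2)y\}$. Then, with absolute constants:*

*(a) If $\lambda>y$, then $\max X_0\ge(1-\delta^2/2)y$.*

*(b) If $t\in U$, then $\|d-y\phi_t\|_\infty\le C\delta y$. Moreover $\lambda=(1+O(\delta))y$, all other eigenvalues lie in $[-y/2,y/2]$, and $d_j\ge cy$ for any integer $j$ nearest to $2t$.*

*(c) $U$ is empty or an interval, and $\dot Y=-(1+O(\delta))\omega y$ on $U$.*

*(d) For $t\in U$,*
$$\lambda^2=X_0(t)^2+(1+O(\delta))\big(Y(t)^2+2Z(t)\big).$$

*Proof.* (a) Let $G$ be a unit top eigenfunction. By (3),
$$y<(1+\eta)y\,\|G\|_4^2/\sqrt\kappa+\rho\eta y.$$
By Lemma 3(2), the distance from $G$ to some $\pm F_t$ tends to 0 with $\eta$. Since $\|\mathsf H(d)\|\le Cy$, (a) holds for small $\eta$.

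(b) We have $\langle d',\phi_t\rangle\ge(1-\delta^2-\rho\eta)y$. Expanding the square gives $\|d'-y\phi_t\|_2\le C\delta y$, which proves the first claim. It follows that $\|\mathsf H(d)-yA_t\|\le C\delta y$, which gives the claims on eigenvalues. The last claim follows from $F(s)\ge F(0)/\sqrt2$ for $|s|\le1/4$, a consequence of $f\ge0$.

(c) The bound on $\|d'-y\phi_t\|_2$ and (4) show that $\operatorname{diam}U\le C\delta$. So for $s$ in the convex hull of $U$ we have $\|d-y\phi_s\|_\infty\le C\delta y$. By (4),
$$\ddot X_0(s)=\langle d,\ddot\phi_s\rangle=-(1+O(\delta))\omega^2y.$$
Thus $X_0$ is concave on that hull, and (c) follows.

(d) Let $\mathsf H^\perp$ be the compression of $\mathsf H(d)$ to $F_t^\perp$, and let $v=\sum_{i\ge1}X_i(t)\psi_i(\cdot-t)$. On $F_t^\perp$ we have $1-A_t\ge2/3$. By (b), the operator $\lambda-\mathsf H^\perp$ therefore lies between $(1-C\delta)y(1-A_t)$ and $(1+C\delta)y(1-A_t)$. The Schur complement formula gives
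$$\lambda-X_0=\langle v,(\lambda-\mathsf H^\perp)^{-1}v\rangle=\frac{1+O(\delta)}y\Big(\frac{Y^2}2+Z\Big).$$
Multiply by $\lambda+X_0=2y(1+O(\delta))$. ∎

### 3.2 The exact tail

Let $(g_j)_{j\in\mathbb Z}$ be independent standard Gaussians. Let $J\subset\mathbb Z$ be finite and take $d=g\mathbf 1_J$. Write $N_J(y)$ for the number of eigenvalues of $\mathsf H(d)$ greater than $y$.

For fixed $\eta>0$, large $y$ and $|J|\le e^y$,
$$\mathbb P\big(d\text{ is not }(y,\eta)\text{-tame}\big)\le2e^{-(1+\eta)y^2/2}.\tag{5}$$
To see this, take $d'_j=d_j\mathbf 1_{|d_j|>\eta y}$. Then
$$\mathbb E\exp\frac{\|d'\|_2^2}{2(1+\eta)}\le\big(1+C_\eta e^{-c_\eta y^2}\big)^{|J|}\le2,$$
and Markov's inequality gives (5).

**Proposition 5.** *For large $y$ and $|J|\le e^y$:*

*(a) The probability that $\mathsf H(d)$ has at least two eigenvalues outside $[-y,y]$ is at most $2e^{-(1+c)y^2/2}$.*

*(b) $\mathbb EN_J(y)\le C|J|e^{-y^2/2}$.*

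*(c) As $y\to\infty$, uniformly over intervals $J$ with $y^9\le|J|\le e^y$,*
$$\mathbb P(N_J(y)\ge1)\sim c_*|J|e^{-y^2/2}.$$

*Proof.* Part (a) follows from (5) and Lemma 4(a),(b), applied to $d$ and $-d$.

*Step 1: reduction to a single value of $t$.* Fix a small $\delta$ and the corresponding $\eta$. Put $\theta_\pm=1\pm C_0\delta$, where $C_0$ is the constant in Lemma 4(d). Let $\tilde J=\bigcup_{j\in J}[\frac j2-\frac14,\frac j2+\frac14]$, a set of measure $|J|/2$. Define
$$E^\pm=\big\{t\in\tilde J:\ X_0>(1-\delta^2)y,\ \ |Y|<\delta,\ \ X_0^2+2\theta_\pm Z>y^2\mp\delta\big\}.$$
We claim that, for tame $d$ and large $y$,
$$(1-C\delta)\frac{\omega y}{2\delta}|E^-|\le\mathbf 1_{\lambda>y}\le(1+C\delta)\frac{\omega y}{2\delta}|E^+|.\tag{6}$$

If $E^-$ is nonempty, then $\lambda>y$ by Lemma 4(d). Lemma 4(c) bounds the measure of $\{t\in U:|Y|<\delta\}$, and this gives the left inequality.

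Conversely, suppose $\lambda>y$, and let $t_*$ maximize $X_0$. Then $Y(t_*)=0$. By Lemma 4(a),(c), $U$ contains $[t_*-c\delta,t_*+c\delta]$. For large $y$, the function $Y$ therefore takes every value in $(-\delta,\delta)$ on $U$. So $\{t\in U:|Y|<\delta\}$ has measure $(1+O(\delta))2\delta/(\omega y)$. This set is contained in $E^+$ by Lemma 4(b),(d), which proves (6).

*Step 2: the untruncated noise.* Fix $t$ and put
$$\bar X_i=(2\kappa)^{-1/2}\sum_{j\in\mathbb Z}g_j\,\psi_i(j/2-t)F(j/2-t).$$
By (2), the $\bar X_i$ are independent $N(0,\alpha_i)$ variables. Define $\bar Y$ and $\bar Z$ from $\bar X$ as before. Then $\bar X_0,\bar Y,\bar Z$ are independent, and the first two are standard Gaussians. Since $\sum_{i\ge2}\alpha_i\le1/6$, the function
$$\Delta(\theta)=\mathbb Ee^{\theta\bar Z}=\prod_{i\ge2}\Big(1-\frac{2\theta\alpha_i}{1-\alpha_i}\Big)^{-1/2}$$
is finite and continuous for $0\le\theta<5/2$. Note that $\Delta(1)=\Delta$.

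For $\theta=\theta_\pm$, consider the seminorm $q(x)=\big(x_0^2+2\theta\sum_{i\ge2}x_i^2/(1-\alpha_i)\big)^{1/2}$ on $\ell^2$. As $z\to\infty$,
$$\mathbb P\big(\bar X_0>0,\ q(\bar X)>z\big)\sim\Delta(\theta)\frac{e^{-z^2/2}}{z\sqrt{2\pi}}.\tag{7}$$
Indeed, condition on $\theta\bar Z=s$. The conditional probability, divided by $e^{-z^2/2}/(z\sqrt{2\pi})$, tends to $e^s$. It is bounded by
$$\frac{Ce^sz}{1+\sqrt{(z^2-2s)_+}}\le Ce^s(1+\sqrt s),$$
so dominated convergence applies. The same argument shows that (7) remains true with the extra constraint $\bar X_0>(1-\delta^2)z+O(1)$. For fixed $s$, that constraint is eventually inactive.

*Step 3: truncation to $J$.* Write $\bar X=X+X^c$, where $X^c$ is the sum over $j\notin J$. Both $X+X^c$ and $X-X^c$ have the law of $\bar X$, and $q(X)\le\max_\pm q(X\pm X^c)$. So (7) gives, for every $t$,
$$\mathbb P(t\in E^\pm)\le Ce^{-y^2/2}/y.\tag{8}$$
Take expectations in (6) for one fixed $\delta$. Since $N_J(y)\le1$ for tame $d$ and $N_J(y)\le|J|$ always, (5) and (8) prove (b).

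Now suppose $\operatorname{dist}(2t,\mathbb Z\setminus J)\ge y^8$. Since $\sum_i\psi_i(s)^2=\|k_s\|_2^2=1$, Lemma 3(4) gives
$$\mathbb E\|X^c\|_2^2=(2\kappa)^{-1}\sum_{j\notin J}F(j/2-t)^2\le Cy^{-8}.$$
As $X^c$ is Gaussian, $\mathbb P(\|X^c\|_2>y^{-2})\le2e^{-cy^4}$. Shifting thresholds by $O(y^{-2})$ does not affect (7). Therefore, uniformly over such $t$,
$$\mathbb P(t\in E^\pm)\sim\mathbb P(|\bar Y|<\delta)\,e^{\pm\delta/2}\,\Delta(\theta_\pm)\frac{e^{-y^2/2}}{y\sqrt{2\pi}}.$$
In case (c), the remaining $t\in\tilde J$ form a set of measure $o(|J|)$, and (8) controls them. Take expectations in (6), use (5), and let $y\to\infty$ and then $\delta\to0$. This gives
$$\frac{\mathbb P(\lambda>y)}{|J|e^{-y^2/2}}\longrightarrow\frac12\cdot\frac{\omega\Delta}{2\pi}=c_*.\qquad∎$$

## 4. Gaussian entries

Changing $a_0$ only translates the spectrum. Its contribution to $\xi^\pm_{n,k}$ is $O(u|a_0|/\sqrt n)$. This tends to 0 in $L^2$, and in $L^\gamma$ under (SV). So from now on we take $a_0\sim N(0,2)$. In this section $a_1,\dots,a_{n-1}$ are standard Gaussians.

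### 4.1 Circulant embedding

As in [13], add an independent $a_n\sim N(0,2)$ and set
$$d_j=(2n)^{-1/2}\Big(a_0+(-1)^ja_n+2\sum_{k=1}^{n-1}a_k\cos\frac{\pi jk}n\Big),\qquad j\in\mathbb Z_{2n}.\tag{9}$$
Then $d_{-j}=d_j$. By orthogonality of cosines [13, Lemma 18], $d_0,\dots,d_n$ are independent centered Gaussians. They have variance 1, except that $d_0$ and $d_n$ have variance 2.

Let $W_{jm}=(2n)^{-1/2}e^{-\pi ijs_m}$ for $-n<j\le n$ and $0\le m<n$, and let $D=\operatorname{diag}(d)$. Then $W$ is an isometry, and Fourier inversion gives $M=\rho W^*DW$. So $M$ has the same nonzero eigenvalues as $\rho PDP$, where $P=WW^*$ is the projection with entries
$$P_{jj}=\frac12,\qquad P_{jl}=\frac{\sin(\pi(j-l)/2)}{2n\sin(\pi(j-l)/2n)}\quad(j\ne l).$$
Distances in $\mathbb Z_{2n}$ are cyclic, and $|P_{jl}|\le1/\operatorname{dist}(j,l)$.

We identify an arc $J\subset\mathbb Z_{2n}$ with an interval of $\mathbb Z$. Changing representatives only conjugates the principal submatrix $P[J]$ by a diagonal matrix of signs. For $|J|\le n$, the entries of $P[J]-\Pi[J]$ are $O(|J|/n^2)$. Hence
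$$\|P[J]^{1/2}-\Pi[J]^{1/2}\|\le\|P[J]-\Pi[J]\|^{1/2}\le C|J|/n.\tag{10}$$
The matrix $\rho\,\Pi[J]^{1/2}D[J]\,\Pi[J]^{1/2}$ has the same nonzero eigenvalues as $\mathsf H(d\mathbf 1_J)$. We keep the notation $N_J(y)$ for the number of these eigenvalues above $y$, also when $J$ is a subset of an arc. For a Hermitian matrix $H$, let $N(H,y)$ be the number of its eigenvalues above $y$.

### 4.2 Decoupling

Set
$$\tau=u^{1/4},\qquad\ell=\lceil u^{12}\rceil,\qquad r=\ell^2,\qquad R=\ell^3,\qquad L=\lfloor e^{\sqrt u}\rfloor,\qquad\varepsilon=u^{-6/5}.$$
The next lemma is deterministic.

**Lemma 6.** *Let $d\in\mathbb R^{\mathbb Z_{2n}}$ and $S\subset\mathbb Z_{2n}$. Let $\mathcal J$ be a partition of $\mathbb Z_{2n}$ into arcs of at most $e^u$ points. Assume that*

- *$\|d\|_\infty\le3u$, and $|d_j|\le\tau$ for $j\notin S$;*
- *every arc of $r$ points contains at most $u^2$ points of $S$;*
- *each point of $S$ is at distance more than $r$ from the complement of its arc in $\mathcal J$.*

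*Put $Q=\bigoplus_{J\in\mathcal J}P[J]^{1/2}$, $H=\rho PDP$ and $H'=\rho QDQ$. If $v$ is a unit vector in the spectral subspace of $H$, or of $H'$, for $[u/5,\infty)$, then*
$$|\langle v,(H-H')v\rangle|\le Cu^{-5/4}.\tag{11}$$
*Consequently, for $y\ge u/4$,*
$$\sum_{J\in\mathcal J}N_J(y+\varepsilon/3)\le N(H,y)\le\sum_{J\in\mathcal J}N_J(y-\varepsilon/3).\tag{12}$$

*Proof.* We write $\mathbf 1_\Sigma$ also for the coordinate projection onto a set $\Sigma$. Suppose that $|K_{jl}|\le\mathbf 1_{\operatorname{dist}(j,l)\ge m}/\operatorname{dist}(j,l)$, and that $\Sigma$ has at most $p$ points in each arc of $m$ points. Then $K\mathbf 1_\Sigma$ has absolute column sums at most $C\log n$ and absolute row sums at most $C(p/m)\log n$. The Schur test gives
$$\|K\mathbf 1_\Sigma\|\le Cu^2\sqrt{p/m}.$$

Let $S'$ be the $\ell$-neighbourhood of $S$, and put $B=Q^2$. Apply this bound with $(m,p)=(\ell,u^2)$ and with $(m,p)=(\lfloor r/2\rfloor,3\ell u^2)$. We get
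$$\|\mathbf 1_{(S')^c}P\mathbf 1_S\|\le Cu^{-3},\qquad\|(P-B)\mathbf 1_{S'}\|\le Cu^{-3}.$$
Since $0\le B\le1$, we have $(Q-B)^2\le B-B^2=\sum_J\mathbf 1_JP\mathbf 1_{J^c}P\mathbf 1_J$. Hence
$$\|(Q-B)\mathbf 1_{S'}\|\le\max_J\|\mathbf 1_{J^c}P\mathbf 1_{J\cap S'}\|\le\|(P-B)\mathbf 1_{S'}\|.$$
It follows that, for every diagonal matrix $D'$,
$$\|(P-Q)\mathbf 1_{S'}\|\le Cu^{-3},\qquad\|(P-Q)D'P\mathbf 1_S\|\le Cu^{-3}\|D'\|.\tag{13}$$

Put $H_0=\rho P\mathbf 1_SDP$ and $\Xi=H-H'$. By the first bound in (13), both $H$ and $H'$ are within $C\tau$ of $H_0$ in norm. In particular, $\|\Xi\|\le C\tau$. Next, write
$$\Xi=\rho(P-Q)DP+\rho QD(P-Q).$$
The second bound in (13), with $D'=D$ and $D'=1$, gives $\|\Xi P\mathbf 1_S\|\le Cu^{-2}$. Thus $\|\Xi H_0\|\le C/u$. Expanding around $H_0$,
$$\|H\Xi H\|+\|H'\Xi H'\|\le C(1+\tau/u+\tau^3)\le Cu^{3/4}.$$
The vector $v$ equals $Hw$ or $H'w$ for some $w$ with $\|w\|\le5/u$. This proves (11). The min–max principle and (10) then give (12). ∎

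### 4.3 Independent blocks

Return to the Gaussian sequence (9), and let $S=\{j:|d_j|>\tau\}$. Let $\Omega$ be the event that

- $\|d\|_\infty\le3u$;
- every arc of $R$ points contains at most $u^2$ points of $S$;
- no point of $S$ is within distance $R$ of $0$ or $n$.

Any set of more than $u^2$ sites carries at least $u^2/2$ independent variables $d_j$. Since $n=e^{u^2/2}/c_*$, union bounds give
$$\mathbb P(\Omega^c)\le4ne^{-9u^2/4}+2n\big(2Re^{-\tau^2/4}\big)^{u^2/2}+CRe^{-\tau^2/4}\le e^{-c\sqrt u}.$$

We use two partitions.

*The random partition $\mathcal J$.* Cut between every two adjacent sites that are both at distance more than $r$ from $S$. This partition is symmetric under $j\mapsto-j$. On $\Omega$, an arc of $R$ points has at most $Cu^2r=o(R)$ sites within distance $r$ of $S$, so it contains a cut. Thus all arcs of $\mathcal J$ have at most $R$ points. The sites $0$ and $n$ are singletons and contribute no eigenvalue above $\rho\tau$. On each other arc, the $d_j$ are distinct members of the family $d_1,\dots,d_{n-1}$.

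*The deterministic partition $\mathcal I$.* Choose intervals $I_1,\dots,I_m\subset(0,n)$ of $L$ points each, with $m\sim n/L$. Choose them so that the $2m$ arcs $\pm I_i$ are at mutual distance at least $3r$, all gaps have $O(L)$ points, and the complement $\Gamma$ of their union has $O(nr/L)$ points. Obtain $\mathcal I$ by cutting each gap in the middle.

Define
$$N^*(y)=\sum_{i=1}^mN_{I_i}(y),\qquad\mathcal R(y)=\sum_J\big(N_J(y)+N_{J\setminus\Gamma}(y)\big).$$
The second sum runs over the deterministic family of all arcs that have at most $R$ points, meet $\Gamma$, and avoid $0$ and $n$. There are at most $|\Gamma|R^2$ such arcs. By Proposition 5(b), for $y\ge u/4$,
$$\mathbb EN^*(y)\le Cne^{-y^2/2},\qquad\mathbb E\mathcal R(y)\le C|\Gamma|R^3e^{-y^2/2}\le e^{-\sqrt u/2}\,ne^{-y^2/2}.\tag{14}$$

Let $d^\circ=d\mathbf 1_{\Gamma^c}$. On $\Omega$, Lemma 6 applies to each of the triples
$$(d,S,\mathcal J),\qquad(d^\circ,S,\mathcal J),\qquad(d^\circ,S\setminus\Gamma,\mathcal I).$$
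The block counts of the first two triples differ by at most $\mathcal R$. The last two triples have the same matrix $H$. The block count of the third is $2N^*$, because $N_{-I_i}=N_{I_i}$ by reflection. Chaining (12) gives, on $\Omega$ and for all $y\ge u/3$,
$$2N^*(y+\varepsilon)-\mathcal R(y-\varepsilon)\le N(M,y)\le2N^*(y-\varepsilon)+\mathcal R(y-\varepsilon).\tag{15}$$
The same holds for $-M$, with $-d$ in place of $d$.

**Proposition 7.** *For Gaussian entries:*

*(a) The conclusion of Theorem 1 holds.*

*(b) $\mathbb P(|\xi^+_{n,1}|>x)\le Ce^{-x}$ for $0\le x\le u^{1/4}$.*

*(c) The sums $\sum_k\exp(2\xi^\pm_{n,k})$ are bounded in probability.*

*Proof.* By Proposition 5(c) and the definition of $u$, uniformly for $|x|\le2u^{1/4}$,
$$m\,\mathbb P\big(N_{I_1}(u+x/u)\ge1\big)\sim e^{-x}.\tag{16}$$

(a) By Proposition 5(a), with probability tending to 1, none of the operators $\mathsf H(d\mathbf 1_{I_i})$ has two eigenvalues outside $[-(u-1),u-1]$. These operators have i.i.d. spectra, whose law is invariant under a change of sign. By (16) and the Poisson limit for multinomial counts, their rescaled upper and lower extreme eigenvalues converge to two independent Poisson processes of intensity $e^{-x}dx$. This includes joint convergence of the counts in half-lines $(x,\infty)$. Now use (14), (15) and $u\varepsilon\to0$.

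(b) The upper tail follows from (14), (15) and Markov's inequality. For the lower tail, (14)–(16) give
$$\mathbb P\big(N(M,u-x/u)=0\big)\le\mathbb P(\Omega^c)+Ce^{x-\sqrt u/2}+\exp(-e^x/2)\le Ce^{-x}.$$

(c) By symmetry it suffices to treat the sign $+$. Eigenvalues below $u/2$ contribute at most $ne^{-u^2}\to0$. Those above $u$ contribute an amount bounded in probability, by (a). For integers $1\le k\le u^2/2+1$, (14) and (15) give $\mathbb E[N(M,u-k/u)\mathbf 1_\Omega]\le Ce^k$. So the expected contribution of the remaining eigenvalues on $\Omega$ is at most $C\sum_{k\ge1}e^ke^{-2(k-1)}<\infty$. ∎

### 4.4 Eigenvectors

Write $\Lambda_2=\lambda_1+\lambda_2$. Let $\mathsf E$ project onto the top two eigenvectors of a Hermitian matrix $H$, and let $\mathsf E'$ be any orthogonal projection of rank two. Expanding in an eigenbasis of $H$ gives
$$\Lambda_2(H)-\operatorname{tr}(H\mathsf E')\ge(\lambda_2-\lambda_3)\big(2-\operatorname{tr}\mathsf E\mathsf E'\big)=\tfrac12(\lambda_2-\lambda_3)\|\mathsf E-\mathsf E'\|_{\rm HS}^2.\tag{17}$$

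Let $\mathcal T=n^{-1}\mathbb Z\cap(0,n/2)$. We prove that, for Gaussian entries,
$$\min_{t\in\mathcal T}\|\mathsf E_n-K_t\|\to0\quad\text{in probability}.\tag{18}$$
The statements below hold with probability tending to 1.

Take $H$ and $H'$ from Lemma 6 for the random partition $\mathcal J$. The blocks of $H'$ on $J$ and $-J$ are mirror images. So $H'$ has a real unit top eigenvector $w$ supported on one arc $J\subset(0,n)$, and $\check w(j)=w(-j)$ is another top eigenvector. Put $\mathsf E'=ww^*+\check w\check w^*$.

By (11), $\Lambda_2(H)-\operatorname{tr}(H\mathsf E')\le Cu^{-5/4}$. By Proposition 7(a), $u(\lambda_2(H)-\lambda_3(H))$ converges in law to a positive variable. Hence (17) gives
$$\|W\mathsf E_nW^*-\mathsf E'\|\to0\quad\text{in probability}.$$

It remains to identify $w$. Fix $\delta$ and $\eta$ as in Lemma 4, and put $y=u-1$. By (5) and a union bound over at most $nR$ arcs, $d\mathbf 1_J$ is $(y,\eta)$-tame. The top eigenvalue of $\mathsf H(d\mathbf 1_J)$ exceeds $y$. Lemma 4, followed by rounding, gives $t\in\mathcal T$ with
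$$\|d\mathbf 1_J-y\phi_t\|_\infty\le C\delta y.$$
A site nearest to $2t$ lies in $S\cap J$, so it is more than $r$ away from $J^c$.

The unit vector $z=VF_t$ satisfies $\Pi z=z$, and $z_J=z\mathbf 1_J$ satisfies $\|z-z_J\|\to0$. By (10), $P[J]z_J=z_J+o(1)$. Since $0\le1-\sqrt x\le1-x$ on $[0,1]$, also $Qz_J=z_J+o(1)$. Consequently
$$\langle z_J,H'z_J\rangle=\langle d\mathbf 1_J,\phi_t\rangle+o(u)=(1+O(\delta))y.$$
The block of $H'$ on $J$ has top eigenvalue $(1+O(\delta))y$, and its other eigenvalues are at most $y/2+o(1)$. After choosing the sign of $w$, we get $\|w-z_J\|=O(\sqrt\delta)$.

Finally, Riemann sums give $(Wp_t)_j=z_j+o(1)$, uniformly for bounded $|j-2t|$. Since $\|Wp_t\|\to1$ and $z$ decays uniformly away from $2t$, it follows that $\|Wp_t-z_J\|\to0$. The mirror statement holds for $p_{-t}$. Thus $\|\mathsf E'-WK_tW^*\|=O(\sqrt\delta)$. Letting $\delta\to0$ proves (18).

## 5. General entries

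### 5.1 Replacement

Let $a=(a_1,\dots,a_{n-1})$, and let $g$ be a standard Gaussian vector of the same length. We use the same $a_0$ in both ensembles, and condition on it when applying the next lemma.

**Lemma 8.** *Let $\mathcal M_1,\dots,\mathcal M_s$ be Hermitian matrices of any sizes that depend affinely on $a$, with $\|\partial\mathcal M_i/\partial a_k\|\le C_1/\sqrt n$. Let $h:\mathbb R^s\to\mathbb R$ be a bounded $C^3$ function whose derivatives of orders 1 to 3 are bounded by $C_1$. For $\beta>0$, put*
$$\chi(a)=h\big(\log\operatorname{tr}e^{\beta\mathcal M_1},\dots,\log\operatorname{tr}e^{\beta\mathcal M_s}\big).$$
*Then, with $C$ depending only on $C_1$ and $s$,*
$$|\mathbb E\chi(a)-\mathbb E\chi(g)|\le C\,\frac{\beta^2}n\sum_k\mathbb E\Big[a_k^2\min\Big(1,\frac{\beta|a_k|}{\sqrt n}\Big)\Big]+\frac{C\beta^3}{\sqrt n}.$$

*Proof.* Let $\mathcal X$ and $\mathcal B$ be Hermitian. By Duhamel's formula, the $p$-th derivative of $\operatorname{tr}e^{\mathcal X}$ in direction $\mathcal B$ is an average of the traces
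$$\operatorname{tr}\big(e^{t_0\mathcal X}\mathcal Be^{t_1\mathcal X}\cdots\mathcal Be^{t_p\mathcal X}\big),\qquad t_i\ge0,\quad\textstyle\sum t_i=1.$$
Hölder's inequality for Schatten norms bounds each of them by $\|\mathcal B\|^p\operatorname{tr}e^{\mathcal X}$. Hence $|\partial_k^p\chi|\le C(\beta/\sqrt n)^p$ for $p=1,2,3$.

Replace $a_k$ by $g_k$ one coordinate at a time, and expand to second order in that coordinate about 0. The polynomial terms have equal expectations. The remainder at $x$ is at most $C\min(|\beta x/\sqrt n|^2,|\beta x/\sqrt n|^3)$. Sum over $k$. ∎

### 5.2 Proof of Theorem 1

Fix $k$ and a sign. Let $\mathcal N$ be the operator induced by $u(\pm M-u)$, acting as a derivation on $\bigwedge^k\mathbb C^n$. It is affine in $a$. Its eigenvalues are the sums $\xi^\pm_{n,i_1}+\dots+\xi^\pm_{n,i_k}$ with $i_1<\dots<i_k$. Put
$$\Psi_b=b^{-1}\log\operatorname{tr}e^{b\mathcal N},\qquad\Psi_\infty=\lambda_1(\mathcal N)=\xi^\pm_{n,1}+\dots+\xi^\pm_{n,k}.$$
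The inequality $\operatorname{tr}e^{2b\mathcal N}\le e^{b\Psi_\infty}\operatorname{tr}e^{b\mathcal N}$ gives
$$0\le\Psi_b-\Psi_{2b}\le\Psi_b-\Psi_\infty\le2(\Psi_b-\Psi_{2b}).\tag{19}$$
For $b\ge2$ we also have
$$\Psi_b-\Psi_\infty\le\frac1b\log\operatorname{tr}e^{2(\mathcal N-\Psi_\infty)}\le\frac1b\Big(k\log\sum_ie^{2\xi^\pm_{n,i}}-2\Psi_\infty\Big).$$
For Gaussian entries, the bracket is bounded in probability by Proposition 7. So, for every $\delta>0$,
$$\lim_{b\to\infty}\limsup_{n\to\infty}\mathbb P(\Psi_b-\Psi_\infty>\delta)=0.\tag{20}$$

Now fix $b$. Apply Lemma 8 with $\beta=bu$ to the matrices $\mathcal N/u$ and $2\mathcal N/u$. By (L), the error tends to 0. Thus smooth test functions of $(\Psi_b,\Psi_{2b})$ have asymptotically equal expectations in the two ensembles. This holds jointly for finitely many $k$ and both signs.

By (19), property (20) is equivalent to the same property for $\Psi_b-\Psi_{2b}$. It therefore holds for general entries too. Letting $n\to\infty$ and then $b\to\infty$ shows that the partial sums $\Psi_\infty$ have the same joint limit in both ensembles. Taking successive differences in $k$ and using Proposition 7(a) gives the convergence in Theorem 1.

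The formula for $\lambda_1(T_n)$ follows from
$$u=\sqrt{2\log n}+\frac{\log c_*}{\sqrt{2\log n}}+O\big((\log n)^{-3/2}\big).$$
The formula for $\|T_n\|$ follows because $\max(\zeta_1^+,\zeta_1^-)-\log2$ is a standard Gumbel variable. ∎

### 5.3 Proof of Theorem 2

Take $\beta=u^6$. Under (SV), the error in Lemma 8 is $O(n^{-c})$. For a Hermitian matrix $\mathcal M$ of size at most $n^4$,
$$0\le\beta^{-1}\log\operatorname{tr}e^{\beta\mathcal M}-\lambda_1(\mathcal M)\le Cu^{-4}.\tag{21}$$

(a) Write $\xi=\xi^+_{n,1}$. Lemma 8 with smooth cutoffs, together with (21), transfers Proposition 7(b) to general entries:
$$\mathbb P(|\xi|>x)\le Ce^{-x},\qquad0\le x\le u^{1/4}.$$
It remains to show that $\mathbb E[|\xi|^\gamma;\ |\xi|>u^{1/4}]\to0$.

We truncate as in [13]. For $0\le k<n$, let $a_k'$ be the centered version of $a_k\mathbf 1_{|a_k|\le n^{1/\gamma}}$, and let $a_k''=a_k-a_k'$. Split $M=M'+M''$ accordingly.

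We have $\|M'\|\le\rho\max_j|d_j(a')|$, where $d_j(a')$ is given by (9) with $a_n=0$. Bernstein's inequality gives
$$\mathbb P(|d_j(a')|>x)\le2\exp\big(-c\min(x^2,\ xn^{1/2-1/\gamma})\big).$$
Hence $\mathbb E\|M'\|^{2\gamma}\le Cu^{2\gamma}$.

Also $\|M''\|\le Cn^{-1/2}\sum_k|a_k''|$. Rosenthal's inequality gives
$$\mathbb E\Big(\sum_k|a''_k|\Big)^\gamma\le C\Big(\sum_k\mathbb E|a_k''|\Big)^\gamma+C\sum_k\mathbb E|a_k''|^\gamma\le Cn.$$
Since $|\xi|\le u^2+u\|M'\|+u\|M''\|$, Cauchy–Schwarz yields
$$\mathbb E\big[|\xi|^\gamma;\ |\xi|>u^{1/4}\big]\le Cu^{2\gamma}e^{-u^{1/4}/2}+Cu^\gamma n^{1-\gamma/2}\to0.$$
So $|\xi|^\gamma$, and hence $|\mathcal G_n|^\gamma$, is uniformly integrable. The standard Gumbel law has mean $\gamma_E$ and variance $\pi^2/6$, which gives the stated formulas.

(b) We detect the eigenvectors through a perturbation of the eigenvalues. Put
$$\Theta=u^2\Big(\max_{t\in\mathcal T}\Lambda_2(M+u^{-2}K_t)-\Lambda_2(M)\Big).$$
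By Ky Fan's variational principle, $\max_{t\in\mathcal T}\operatorname{tr}(\mathsf E_nK_t)\le\Theta\le2$. So (18) gives $\Theta\to2$ in probability for Gaussian entries.

The quantity $\Lambda_2(M)$ is the top eigenvalue of the derivation induced by $M$ on $\bigwedge^2\mathbb C^n$. The maximum over $t$ is the top eigenvalue of a direct sum of at most $n^2$ such derivations. Both matrices are affine in $a$, have derivatives of norm $O(n^{-1/2})$, and have size at most $n^4$. By Lemma 8 and (21), $\Theta\to2$ in probability for general entries as well.

Let $t$ attain the maximum, and let $\mathsf E'$ project onto the top two eigenvectors of $M+u^{-2}K_t$. Then
$$2-\Theta=\big(2-\operatorname{tr}K_t\mathsf E'\big)+u^2\big(\Lambda_2(M)-\operatorname{tr}M\mathsf E'\big).$$
Both terms are nonnegative, so both tend to 0 in probability. The first gives $\|K_t-\mathsf E'\|\to0$. The second, with (17) and Theorem 1, gives $\|\mathsf E_n-\mathsf E'\|\to0$. ∎

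### 5.4 The tail condition cannot be relaxed to $O(1/\log x)$

Fix $\nu>0$. Let the entries be i.i.d. and symmetric, with variance 1 and with density $\nu/(2|x|^3\log^2|x|)$ for large $|x|$. Then $\mathbb E[a^2\mathbf 1_{|a|>x}]=\nu/\log x$ for large $x$.

Truncate at $b_n=\sqrt n(\log n)^{-3/4}$. Since $n\,\mathbb P(|a|>b_n)=O((\log n)^{-1/2})$, the truncation leaves $T_n$ unchanged with probability tending to 1. The truncated entries have standard deviation
$$v_n=1-\frac{\nu+o(1)}{\log n}.$$
After division by $v_n$ they satisfy (L): splitting at $n^{1/4}$ bounds the expression in (L) by $O((\log n)^{-1/4})$. Theorem 1 applies to these normalized entries, and $u^2(v_n-1)\to-2\nu$. Therefore
$$\xi^+_{n,1}\Rightarrow\zeta_1^+-2\nu,$$
and the conclusion of Theorem 1 fails for this law.
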